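\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,times,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\hat{\mathbb C}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Discrete rational functions]{The existence and convergence of discrete rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Branched circle packings of the sphere are the discrete counterparts of rational functions. A general construction has been known only for polynomial branching, where a stereographic projection reduces the problem to the plane. We treat arbitrary branching, under a condition on the lengths of edge cycles that becomes the classical necessary condition in the polynomial case, and we compute the algebraic number of packings. If no two branch vertices are adjacent, this number is positive and equals the number of rational functions with prescribed generic critical points of the same orders. For simple branching it is a Catalan number. As the mesh tends to zero, the packings approach rational functions, and every rational function with the limiting critical points is approached. The main tool is a branched version of Koebe's theorem on circle domains.
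\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Rodin and Sullivan \cite{RS} proved that circle packings approximate the Riemann mapping, and He and Schramm \cite{HS96} extended this to arbitrary combinatorics. For vertex scaling, the convergence of discrete uniformizations was proved by Gu--Luo--Wu \cite{GLW} and Wu--Zhu \cite{WZ} in positive genus, and by Luo--Wu--Zhu \cite{LWZ} in genus zero. See \cite{LSW,LL,LLRZ} for further developments. Genus zero is exceptional, because the variational principles of Euclidean and hyperbolic geometry lose their convexity on the sphere. The argument of \cite{LWZ}, like the usual proof of the circle packing theorem, avoids the difficulty by sending a vertex to infinity and working in the plane.

This reduction requires infinity to have a single preimage, so among all holomorphic maps of the sphere it reaches only the polynomials. For circle packings the polynomial theory dates from the 1990s. Bowers \cite{Bow93} and Dubejko \cite{Dub95} characterized the branching of packings of a disk, Dubejko \cite{Dub97} studied discrete polynomials, and Bowers and Stephenson \cite{BS} proved existence and uniqueness on the sphere when one vertex carries half of the branching. To our knowledge, existence for general rational branching has remained open since then. See \cite{Ste,ACS,Bow20} for discussions.

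In this paper we prove existence and convergence theorems for circle packings with rational branching. Uniqueness fails, as it does for rational functions with given critical points. It is replaced by an exact formula for the number of packings counted with signs.

\subsection{Set up and the main theorems}
Let $T$ be an oriented simplicial triangulation of the sphere, with vertex set $V$, edge set $E$ and $n=|V|$. A \emph{disk} is a closed round disk in $\Ch\cong\mathbb S^2$. Distances, centers and radii are spherical unless stated otherwise, and $G=PSL(2,\C)$.

A \emph{packing} for $T$ is a family of disks $Q=(Q_v)_{v\in V}$ such that $Q_u$ and $Q_v$ are externally tangent whenever $uv\in E$. Other pairs of disks may overlap. The three disks of a positively oriented face $uvw$ leave two curvilinear triangles. The \emph{interstice} of the face is the triangle whose positively oriented boundary visits the three circles in the order $u,v,w$. The sides of the interstices around $v$ fit end to end and cover $\partial Q_v$ some number $m_v+1\geq1$ of times. We call $m=(m_v)$ the \emph{branching} of $Q$, and $v$ a \emph{branch vertex} if $m_v>0$.

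By Koebe's theorem \cite{Koe} there is a packing $P$ with $m=0$, unique up to $G$, and its disks have disjoint interiors. The M\"obius maps from the interstices of $P$ to those of $Q$ extend to a branched covering $F$ of the sphere that takes $P_v$ onto $Q_v$ with degree $m_v+1$. We call $F$ a \emph{discrete rational function}. Its degree $d$ satisfies
\begin{equation}\label{RH}
\sum_{v}m_v=2d-2,\qquad \max_v m_v\leq d-1.
\end{equation}

Let $\kappa(m)$ be the constant term of the Laurent polynomial
$$
(1-z^2)\prod_{v}\left(z^{m_v}+z^{m_v-2}+\dots+z^{-m_v}\right),
$$
and set $\kappa(m)=0$ if some $m_v$ is negative. This is the dimension of the space of $SL_2$-invariants in $\bigotimes_v \mathrm{Sym}^{m_v}\C^2$. It is positive exactly when (\ref{RH}) holds for an integer $d$. For $2d-2$ branch vertices of order one it is the Catalan number $\frac1d\binom{2d-2}{d-1}$.

A \emph{cycle} $\gamma$ is a simple closed edge path. We write $|\gamma|$ for its length, $\gamma^+$ and $\gamma^-$ for the sets of vertices strictly on its two sides, and $m(\gamma^\pm)$ for the sums of $m$ over these sets.

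\begin{definition}\label{adm}
A vector $m\in\mathbb Z_{\geq0}^V$ with even sum $2d-2$ is \emph{admissible} if every cycle $\gamma$ satisfies
$$
|\gamma|\geq 3+2\min\Big\{m(\gamma^+),\ m(\gamma^-),\ d-1-\max_{v\in\gamma}m_v\Big\}.
$$
\end{definition}

Fix a face $\sigma_0$. Every packing is M\"obius equivalent to exactly one packing that has the same three disks at $\sigma_0$ as $P$. Let $Z(m)$ be the set of these normalized packings with branching $m$. Tangency along an edge $e$ is expressed by the equation $I_e=1$ for the inversive distance, so we have $3n-9$ equations in $3n-9$ unknowns. The set $Z(m)$ is open and closed in the solution set of this system. If it is compact, the system has a local Brouwer degree at $Z(m)$. We denote this degree by $\#(T,m)$, with the sign chosen so that $P$ counts $+1$. When all the packings in $Z(m)$ are infinitesimally rigid, $\#(T,m)$ is their number counted with the signs of the Jacobians.

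For $N\in\mathbb Z_{\geq0}^E$ put $(\partial N)_v=\sum_{e\ni v}N_e$. We identify a set of edges with its indicator function.

\begin{theorem}\label{main}
If $m$ is admissible for $T$, then $Z(m)$ is compact and
\begin{equation}\label{formula}
\#(T,m)=\sum_{S\subset E}(-1)^{|S|}\,\kappa(m-\partial S).
\end{equation}
In particular, if $m$ is admissible and no two branch vertices are adjacent, then $\#(T,m)=\kappa(m)$, and a packing with branching $m$ exists if and only if $\max_v m_v\leq d-1$.
\end{theorem}

\begin{remark}\rm
Suppose that $m_{v_\infty}=d-1$ for some vertex $v_\infty$. Then admissibility says that a cycle avoiding $v_\infty$ and enclosing total branching $\mu$ has at least $2\mu+3$ edges, which is the necessary condition of \cite{Bow93,Dub95}. Formula (\ref{formula}) gives $1$ if no branch vertex is adjacent to $v_\infty$, and $0$ otherwise. So Theorem \ref{main} contains the existence theorem of \cite{BS} for tangency packings.

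Negative values occur. The tetrahedron has two normalized packings, $P$ and a mirror image of $P$. The second has $m=(1,1,1,1)$, and (\ref{formula}) gives $2-6+3=-1$.

For general branching, admissibility is not necessary for existence. The mirror image of $P$ on the triangular bipyramid is an example. We do not determine which inadmissible vectors occur.
\end{remark}

Two rational functions are \emph{equivalent} if they differ by postcomposition with an element of $G$. Given distinct points $p_1,\dots,p_s$ and orders $m_1,\dots,m_s\geq1$, let $\cR$ be the finite set of classes of rational functions with exactly these critical points and orders. Each $R\in\cR$ has a multiplicity $\mu(R)\geq1$, recalled in Section 2, and the multiplicities add up to $\kappa(m_1,\dots,m_s)$.

\begin{theorem}\label{conv}
Let $P^k$ be unbranched packings for triangulations $T_k$, such that the largest diameter of a disk or an interstice of $P^k$ tends to zero. Let $m^k$ be admissible for $T_k$, with nonzero entries $m_1,\dots,m_s$ at vertices whose disks converge to the distinct points $p_1,\dots,p_s$.
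\begin{enumerate}
\item[(a)] Every sequence of discrete rational functions $F_k$ on $P^k$ with branching $m^k$ has a subsequence that converges uniformly on $\Ch$, after postcomposition with elements of $G$, to some $R\in\cR$.
\item[(b)] For every $R\in\cR$ there are discrete rational functions $F_k$ on $P^k$ with branching $m^k$, defined for all large $k$, that converge uniformly to $R$. The packings close to $R$, in the sense of Section 6, have local degree $\mu(R)$.
\end{enumerate}
\end{theorem}

No bound on vertex degrees or on ratios of radii is assumed. For large $k$, admissibility holds as soon as no cycle of length at most $2m_i+2$ surrounds the $i$-th branch vertex. Thus, for simple branching near $2d-2$ generic points, a fine triangulation satisfying this local condition has at least $\frac1d\binom{2d-2}{d-1}$ inequivalent packings with the same branching.

\subsection{A formulation for circle domains}
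Koebe \cite{Koe} obtained packings as limits of circle domains whose boundary circles come together. We follow this route, so we first need a branched uniformization theorem for circle domains.

Let $\cD=\Ch\times(0,\pi)$ be the oriented manifold of disks, parametrized by center and radius. Let $\cC\subset\cD^n$ be the connected open set of families $D=(D_v)$ of disjoint disks contained in $\C$, and let $\Omega(D)=\Ch\setminus\bigcup_v D_v$.

A \emph{branched circle map} of type $m$ is a pair $(D,f)$ with $D\in\cC$, such that
\begin{enumerate}
\item[(i)] $f$ is meromorphic and locally injective near $\overline{\Omega(D)}$, with $f(z)=z+O(1/z)$ at $\infty$, and
\item[(ii)] $f$ maps each $\partial D_v$ onto a circle with degree $m_v+1$.
\end{enumerate}
Let $B_v$ be the disk bounded by $f(\partial D_v)$ on the side that corresponds to $D_v$. Let $\cH(m)$ be the space of branched circle maps of type $m$. Convergence in $\cH(m)$ means convergence of the disks together with uniform convergence of the maps near the closure of the limit domain. Put
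$$
\Pi(D,f)=D\in\cC,\qquad \beta(D,f)=(B_v)\in\cD^n.
$$

\begin{theorem}\label{koebe}
The map $\beta$ is a local homeomorphism, and so it makes $\cH(m)$ an oriented manifold. The map $\Pi:\cH(m)\to\cC$ is proper and has degree $\kappa(m)$. In particular, if (\ref{RH}) holds, every domain $\Omega(D)$ carries a branched circle map of type $m$.
\end{theorem}

To compute the degree we shrink the disks to points, where branched circle maps become rational functions. To count packings we let the disks grow until they touch. The Gauss--Bonnet formula shows that admissibility keeps the image disks from degenerating. Some branching can still be absorbed at the points of tangency, and this accounts for the alternating sum in (\ref{formula}).

\subsection{Organization of the paper}
Section 2 collects facts about rational functions and circle domains. Section 3 studies branched circle maps with small disks and proves Theorem \ref{koebe}. Section 4 constructs branched circle maps near a packing. Theorem \ref{main} is proved in Section 5, and Theorem \ref{conv} in Section 6.

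\section{Rational Functions and Circle Domains}

\subsection{Rational functions with prescribed critical points}

\begin{lemma}\label{limit}
Let $R_k$ be rational functions of degree $d\geq1$. After postcomposition with elements of $G$, a subsequence converges locally uniformly outside a finite set to a nonconstant rational function $R$. Suppose in addition that the critical points of $R_k$ have fixed orders $m_i$ and converge to distinct points $p_i$. Then the convergence is uniform, and the critical points of $R$ are the $p_i$, with orders $m_i$.
\end{lemma}

\begin{proof}
The class of $R_k$ is a plane in the space of binary forms of degree $d$. Choose orthonormal bases of these planes and pass to a limit. The ratios converge away from the common zeros of the limit plane.

Under the additional assumption, the Wronskian of the limit plane vanishes exactly at the $p_i$, with orders $m_i$. Let $a<b$ be the orders of vanishing at $p_i$ of the forms in this plane, so that $a+b-1=m_i$. The plane of $R_k$ contains a form vanishing to order $m_i+1$ at its $i$-th critical point. Hence $b\geq m_i+1$ and $a=0$. So there are no common zeros.
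\end{proof}

For any distinct points $c_1,\dots,c_n$ there are finitely many classes of rational functions with critical orders $m_v$ at $c_v$ and no other critical points \cite{EH}. For generic points their number is $\kappa(m)$. This is due to Goldberg \cite{Gol} and Scherbak \cite{Sch}.

Let $\mathcal Q$ be the space of pairs $(R,c)$, where $c=(c_v)$ is a family of distinct points of $\C$ and $R$ is such a function with $R(z)=z+O(1/z)$. By the Riemann existence theorem, the values $b_v=R(c_v)$ are local holomorphic coordinates on $\mathcal Q$. The projection $(R,c)\mapsto c$ is holomorphic, has finite fibers, and is proper by Lemma \ref{limit}. Its local degree at $(R,c)$ is the \emph{multiplicity} $\mu(R)\geq1$. This is the number of classes near $R$ over a generic point near $c$, so it does not depend on the position of $\infty$ or on the points with $m_v=0$. Over every $c$ we have
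\begin{equation}\label{sum}
\sum_R\mu(R)=\kappa(m).
\end{equation}

\begin{lemma}\label{fat}
Let $R$ be a rational function of degree $d$, and let $X$ be a component of the preimage of an open round disk. Then $(\diam X)^2\leq C(d)\area X$.
\end{lemma}

\begin{proof}
Suppose that the estimate fails along a sequence $R_k,X_k$, with open disks $B_k$. After rotating and dilating the source, we may assume that $\area X_k\to0$ and that $\overline{X_k}$ converges to a continuum $X$ with more than one point. By Lemma \ref{limit} we may assume that $R_k$ converges to a nonconstant $R$ outside a finite set.

The radii of the $B_k$ are bounded below, since otherwise $X$ would be finite. Choose $x\in X$ outside the finite set and not critical for $R$, and choose $x_k\in X_k$ converging to $x$. The disk $B_k$ contains a disk of fixed small radius that contains $R_k(x_k)$. Its lift through $x_k$ lies in $X_k$ and has area bounded below, which is a contradiction.
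\end{proof}

\subsection{A bound for the Schwarzian derivative}
We write $\mathcal Sf$ for the Schwarzian derivative. Recall that a locally injective meromorphic function $f$ is locally a ratio of two solutions of $y''+\frac12(\mathcal Sf)y=0$. So if the Schwarzians $\mathcal Sf_k$ converge locally uniformly on a connected open set, and the $f_k$ are normalized by their $2$-jets at a point, then the $f_k$ converge to a locally injective function.

\begin{lemma}\label{schw}
If $f$ is meromorphic and locally injective on $\{|z|<1\}$ and takes every value at most $p$ times, then $|\mathcal Sf(0)|\leq C(p)$.
\end{lemma}

\begin{proof}
We use Zalcman's rescaling argument. Suppose that $|\mathcal Sf_k(0)|\to\infty$. Let $z_k$ maximize $(\frac12-|z|)|\mathcal Sf_k(z)|^{1/2}$ on $\{|z|\leq\frac12\}$, and put $g_k(\zeta)=f_k(z_k+t_k\zeta)$ with $t_k^2\,\mathcal Sf_k(z_k)=2$. Then $\mathcal Sg_k(0)=2$, and $|\mathcal Sg_k|\leq8$ on disks that exhaust $\C$. By Liouville's theorem, $\mathcal Sg_k\to2$. After postcomposition with elements of $G$, the functions $g_k$ converge to $\tan\zeta$. This contradicts the bound on the valence, by Hurwitz's theorem.
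\end{proof}

\subsection{Circle domains}
We use three classical facts.
\begin{enumerate}
\item[(K1)] (Koebe) Take a compact bordered Riemann surface of genus zero, and a local coordinate $z$ that has the value $\infty$ at an interior point. There is a unique conformal map of the surface onto some $\overline{\Omega(D)}$ that has the form $z+O(1/z)$ at this point.
\item[(K2)] A $K$-quasiconformal homeomorphism $\Omega(D)\to\Omega(D')$ extends by repeated reflection to a $K$-quasiconformal homeomorphism of $\Ch$.
\item[(K3)] (Circle Index Lemma \cite{HS93}) If $g$ is an orientation preserving homeomorphism between two circles in $\C$ and has no fixed point, then $g(z)-z$ has nonnegative winding number about $0$.
\end{enumerate}

\section{Branched Circle Maps}

A branched circle map $(D,f)$ extends to a topological branched covering $F$ of the sphere that takes $D_v$ onto $B_v$. We can arrange that $F$ is branched in $D_v$ only at one point, lying over any chosen interior point of $B_v$. We call $F$ a \emph{filling}. Its degree $d$ satisfies (\ref{RH}), so $f$ takes every value at most $d$ times on $\overline{\Omega(D)}$.

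Pulling back the complex structure gives $F=R\circ h$. Here $R$ is rational, and $h$ is a homeomorphism that is conformal on $\Omega(D)$. The interior of $X_v=h(D_v)$ is a component of $R^{-1}(\operatorname{int}B_v)$. We regard a discrete rational function as a filling too, with $D=P$, $B=Q$, and with $\Omega(P)$ the union of the open interstices.

\begin{lemma}\label{proper}
The map $\Pi$ is proper, and $\beta$ is a local homeomorphism.
\end{lemma}

\begin{proof}
Let $(D^k,f_k)\in\cH(m)$ and $D^k\to D\in\cC$. By reflection, $f_k$ extends to a fixed neighborhood of $\overline{\Omega(D)}$. The extension is locally injective, and it has valence at most $2d$ on disks of a fixed small radius. By Lemma \ref{schw} and the normalization at $\infty$, a subsequence converges near $\overline{\Omega(D)}$ to a locally injective function. The limit satisfies (i) and (ii). Thus $\Pi$ is proper.

Fix $(D,f)$, and let $B'$ be close to $\beta(D,f)$. The circle $\partial B'_v$, traversed $m_v+1$ times, lifts under $f$ to a simple closed curve close to $\partial D_v$. These curves bound a domain $\Omega'$. It is the image of $\Omega(D)$ under a diffeomorphism that is $C^1$-close to the identity and equals the identity near $\infty$. Let $\psi:\Omega'\to\Omega(D')$ be given by (K1). Then $(D',f\circ\psi^{-1})\in\cH(m)$ has image $B'$ under $\beta$. It depends continuously on $B'$, by (K2) and the first paragraph.

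Conversely, if $(D_1,f_1)$ is close to $(D,f)$, then $f_1=f\circ\chi$ for a conformal map $\chi=z+O(1/z)$ close to the identity. So $(D_1,f_1)$ arises from this construction.
\end{proof}

\subsection{Maps with small disks}
In the next proposition the number of disks may tend to infinity. The proof combines Schramm's transboundary length--area method \cite{Schr} with the fixed point index method of He and Schramm \cite{HS93,HS96}.

\begin{proposition}\label{small}
Let $F_k=R_k\circ h_k$ be fillings, with $h_k$ fixing $0,1,\infty$. Suppose that $\max_v\diam D^k_v\to0$, and that the branched disks have fixed orders $m_1,\dots,m_s$ and converge to distinct points $p_1,\dots,p_s$. Then $h_k$ converges uniformly to the identity. After postcomposition with elements of $G$, a subsequence of $R_k$, and hence of $F_k$, converges uniformly to some $R\in\cR$.
\end{proposition}

\begin{proof}
Write $\Omega_k=\Omega(D^k)$ and $X_v^k=h_k(D_v^k)$. Let $\lambda_k$ be the norm of $dh_k$ on $\Omega_k$, and let $\lambda_k=\diam X_v^k/\diam D^k_v$ on $D_v^k$. By Lemma \ref{fat}, $\int\lambda_k^2\leq C$. For a circle or a segment $\alpha$ we have
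\begin{equation}\label{trans}
\diam h_k(\alpha)\leq\int_{\alpha\cap\Omega_k}\lambda_k+\sum_{v:\,D_v^k\cap\alpha\neq\emptyset}\diam X_v^k.
\end{equation}

Fix small radii $a<b/2$. Apply (\ref{trans}) to the circles of radius $r\in[a,b]$ about any point, and integrate against $dr/r$. Once all the disks have diameter less than $a/4$, the integral is at most
$$
C\int_{a/2<r<2b}\frac{\lambda_k}{r}\,d\!\area\leq C\Big(\log\frac ba\Big)^{1/2}.
$$
So one of these circles has an image of diameter at most $C(\log(b/a))^{-1/2}$. At least two of $0,1,\infty$ lie outside the circle, so the image of its inside is small when $b/a$ is large. It follows that a subsequence of $h_k$ converges uniformly to a continuous map $h$, and that $\max_v\diam X^k_v\to0$. By Lemma \ref{fat}, the same argument now applies to $h_k^{-1}$, with the roles of $D_v^k$ and $X_v^k$ exchanged. Hence $h$ is a homeomorphism.

We may assume that $\lambda_k$ converges weakly in $L^2$ to some $\lambda$. Integrating (\ref{trans}) over the horizontal segments of a coordinate rectangle and passing to the limit gives
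$$
\int_{y_1}^{y_2}\operatorname{dist}\big(h(x_1+iy),h(x_2+iy)\big)\,dy\leq C\int_{y_1}^{y_2}\!\!\int_{x_1}^{x_2}\lambda\,dx\,dy.
$$
The same holds for vertical segments. So $h\in W^{1,2}$, and $h$ is differentiable almost everywhere by the Gehring--Lehto theorem.

The critical points of $R_k$ converge to the distinct points $h(p_i)$. By Lemma \ref{limit} we may assume that $R_k\to R$ uniformly, so that $F_k\to F=R\circ h$ uniformly.

Let $x\in\C\setminus\{p_1,\dots,p_s\}$ be a point at which $F$ is finite and differentiable, and suppose that $\bar\partial F(x)\neq0$. Choose $a'\neq0$ with $|a'-\partial F(x)|<|\bar\partial F(x)|$, and put $A(z)=F(x)+a'(z-x)$. Then $F-A$ has degree $-1$ at $0$ on a small disk $\Delta$ about $x$. For large $k$ the same is true of $F_k-A$, and $F_k-A$ has no zero on the disks $D^k_v$ that meet $\partial\Delta$. After adding a small generic constant to $A$, it also has no zero on any $\partial D_v^k$.

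The zeros of $F_k-A$ in $\Omega_k\cap\Delta$ contribute positively to the degree, because $F_k$ is holomorphic there. The disks contained in $\Delta$ are unbranched and have small images, so each contributes a nonnegative amount by (K3). This is a contradiction.

Therefore $\bar\partial h=0$ almost everywhere. By Weyl's lemma $h$ is conformal, and so it is the identity. Lemma \ref{limit} now gives $R\in\cR$.
\end{proof}

\subsection{Proof of Theorem \ref{koebe}}\label{degree}
By Lemma \ref{proper}, only the degree remains to be computed. Fix distinct centers $c^0\in\C^n$, and consider the point $(c^0,r)\in\cC$ with small radii $r=(r_v)$.

Let $(R,c^0)\in\mathcal Q$ have coordinates $b^0$. Write $(R_b,c(b))$ for the point of $\mathcal Q$ with coordinates $b$ near $b^0$. Choose a small ball $U$ about $b^0$ such that $c(b)\neq c^0$ on $\overline U\setminus\{b^0\}$.

For $b\in\overline U$ and small $\rho=(\rho_v)$, let $B_v$ be the disk with center $b_v$ and radius $\rho_v$. Remove from $\Ch$ the component of $R_b^{-1}(B_v)$ containing $c_v(b)$, for every $v$, and uniformize the rest by the map $\psi$ of (K1). Then $R_b\circ\psi^{-1}$ is a branched circle map, and this construction is a local inverse of $\beta$. Let $(c',r')$ be its image under $\Pi$.

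As $\rho\to0$, the maps $\psi$ converge to the identity away from the points $c_v(b)$, by normality and the removability of isolated singularities. The removed component at $c_v(b)$ is nearly round, with radius comparable to $\rho_v^{1/(m_v+1)}$. The map $\psi$ preserves the modulus of the ring between this component and a fixed circle around it. Hence, uniformly for $b\in\overline U$,
\begin{equation}\label{asym}
c'=c(b)+o(1),\qquad \log r'_v=\frac{\log\rho_v}{m_v+1}+O(1).
\end{equation}

Take a large constant $C_0$, and consider the region
$$
b\in U,\qquad \Big|\frac{\log\rho_v}{m_v+1}-\log r_v\Big|<C_0\quad\text{for all }v.
$$
Join the map $(c',\log r')$ to the map $\big(c(b),(\frac{\log\rho_v}{m_v+1})_v\big)$ by a linear homotopy. By (\ref{asym}), for small $r$ the homotopy avoids $(c^0,\log r)$ on the boundary of the region. So the region contributes $\mu(R)$ to the degree of $\Pi$.

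The regions for different $R$ are disjoint, and for small $r$ they contain all of $\Pi^{-1}(c^0,r)$. To see the latter, take a sequence of preimages with $r\to0$, and fill them using the centers of the disks $B_v$. The maps in Proposition \ref{small} are holomorphic on a fixed neighborhood of $\infty$, so its conclusion also holds with the normalization $z+O(1/z)$. Thus along a subsequence the fillings converge in $\mathcal Q$ to some $(R,c^0)$, with $\rho\to0$. By (\ref{asym}) the preimages then lie in the corresponding region. Now (\ref{sum}) gives $\deg\Pi=\kappa(m)$. \qed

\section{Estimates near a Packing}

From now on we place $\infty$ inside the interstice of $P$ at $\sigma_0$.

\subsection{Coordinates}
For $B\in\cD^n$ and $e=uv$, let $I_e(B)$ be the inversive distance of $B_u$ and $B_v$. For $B$ near a packing, these disks are disjoint exactly when $I_e>1$, and then we write $I_e=\cosh\ell_e$.

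The group $G$ acts simply transitively on triples of mutually tangent disks, and the three inversive distances are coordinates transverse to this orbit. Choose a transverse slice through the triple of $P$ at $\sigma_0$. For $B$ near a packing, let $\varphi(B)\in G$ be the element that carries a point of the slice to the triple of $B$ at $\sigma_0$. Put
$$
\Psi(B)=\big((I_e(B))_{e\in E},\ \varphi(B)\big)\in\mathbb R^E\times G.
$$

The map $\Psi$ is a local diffeomorphism at $P$. This is the well-known infinitesimal rigidity of $P$. Indeed, for a vector in the kernel of $d\Psi$, the linearized angle sum equations say that the variations of the logarithmic Euclidean radii are harmonic for positive edge weights away from $\sigma_0$. They vanish at $\sigma_0$, so they vanish everywhere, and then the centers do not move.

We orient $\mathbb R^E\times G$ so that $\Psi$ preserves orientation at $P$. Then $\#(T,m)$ is the local degree of $\Psi$ at $Z(m)$.

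If $B_u$ and $B_v$ are disjoint, the closed annulus between them is conformally the quotient of the strip $\{0\leq\operatorname{Im}w\leq\pi\}$ by a translation of length $2\pi^2/\ell_e$. We call $w$ a \emph{flat coordinate}, and a vertical segment across the strip a \emph{cut}. Suppose that the two disks converge to tangent disks. Away from the point of tangency, a suitable flat coordinate then converges to a M\"obius map onto the strip that sends the point of tangency to $\infty$. This defines flat coordinates and cuts for tangent disks as well.

\subsection{Opening the tangencies}
Let $Q$ be a packing with branching $m'$ whose interstice at $\sigma_0$ has $\infty$ in its interior, and let $N\in\mathbb Z_{\geq0}^E$. Choose a cut near each cusp of each interstice. Let $B$ be close to $Q$, with $I_e(B)>1$ for all $e$, and replace the cuts by nearby cuts of the annuli of $B$. For each face, three cuts and three circular arcs bound a hexagon close to the truncated interstice.

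For an edge $e$, the two cuts next to the point of tangency divide the annulus into two sectors. One of them has bounded length in the flat coordinate. Lift the other one, which passes through the narrow gap between the disks, to a rectangle in the strip, and lengthen it by $N_e$ full periods. The length of the resulting rectangle is
\begin{equation}\label{length}
(N_e+1)\frac{2\pi^2}{\ell_e(B)}+O(1).
\end{equation}

Glue the hexagons and the rectangles along the cuts. We obtain a bordered surface of genus zero with a locally injective holomorphic map to $\Ch$. Apply (K1) at the point over $\infty$ in the hexagon of $\sigma_0$. The result is a branched circle map
$$
s_N(B)\in\cH(m'+\partial N).
$$
It does not depend on the cuts, it depends continuously on $B$, and $\beta(s_N(B))=B$. So $s_N$ is an orientation preserving open embedding.

\begin{lemma}\label{open}
Let $B^k\to Q$ with $I_e(B^k)>1$ for all $e$, and let $D^k=\Pi(s_N(B^k))$. Then
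$$
D^k\to\varphi(Q)P,\qquad \frac{\ell_e(B^k)}{\ell_e(D^k)}\to N_e+1.
$$
\end{lemma}

\begin{proof}
Since $\Psi$ is a local diffeomorphism at $P$, there are $\hat D^k\in\cC$ converging to $\varphi(Q)P$ with $\ell_e(\hat D^k)=\ell_e(B^k)/(N_e+1)$. Divide $\Omega(\hat D^k)$ into hexagons and rectangles. Use cuts that correspond in the limit to those of $Q$, under the M\"obius maps between the interstices.

There are diffeomorphisms from these hexagons to the hexagons of $s_N(B^k)$ that converge in $C^1$ to the M\"obius maps. At $\sigma_0$ the limit is the identity, and we take the diffeomorphism to be the identity near $\infty$. In flat coordinates, the restrictions to the cuts converge in $C^1$ to translations. By (\ref{length}), the lengths of corresponding rectangles tend to infinity and their ratio tends to $1$. So linear interpolation extends the maps over the rectangles with dilatation tending to $1$.

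We obtain $K_k$-quasiconformal homeomorphisms $\Omega(\hat D^k)\to\Omega(D^k)$ with $K_k\to1$. They are conformal and have the form $z+O(1/z)$ on a fixed neighborhood of $\infty$. Their extensions given by (K2) converge uniformly to the identity. They also change the modulus of the annulus between two disks by a factor of at most $K_k$. Both assertions follow.
\end{proof}

\section{Proof of the Main Theorem \ref{main}}

Let $m$ be admissible. The main point is that every branched circle map over a domain close to $\Omega(P)$ comes from the construction of Section 4.

\begin{proposition}\label{degen}
Let $(D^k,f_k)\in\cH(m)$ with $D^k\to P$, and let $B^k=\beta(D^k,f_k)$. Then there are $N\in\mathbb Z^E_{\geq0}$ and $Q\in Z(m-\partial N)$ such that, along a subsequence, $B^k\to Q$ and $(D^k,f_k)=s_N(B^k)$.
\end{proposition}

The proof of Theorem \ref{main} has three steps.
\begin{enumerate}
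\item[(a)] Show that $f_k$ has a nonconstant limit on every interstice of $P$.
\item[(b)] Describe $f_k$ near the points of tangency, which proves Proposition \ref{degen}.
\item[(c)] Compare the degrees of $\Pi$ and $\Psi$.
\end{enumerate}
We write $\Omega_k=\Omega(D^k)$, and we pass to subsequences without further mention.

\subsection{Step 1: The comparison of scales}
Let $J_\sigma$ be the closed interstice of $P$ at the face $\sigma$, with its three cusps removed. By reflection and Lemma \ref{schw}, there are $M^k_\sigma\in G$ such that $(M^k_\sigma)^{-1}\circ f_k$ converges near every compact subset of $J_\sigma$ to a locally injective function $g_\sigma$. Because of the normalization at $\infty$, we can take $M^k_{\sigma_0}$ to be the identity. We claim that every sequence $M^k_\sigma$ is bounded.

Suppose not. Let $G$ act on the upper half-space $\mathbb H^3$, fix $o\in\mathbb H^3$, and put $x^k_\sigma=M^k_\sigma(o)$. The distance between some two of these points tends to infinity. Until we reach a contradiction, we drop the normalization at $\infty$ and postcompose $f_k$ with an element of $G$ so that these two points lie on the vertical axis.

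Consider the quantities
$$
\log|x^k_\sigma|,\qquad \log\min_{z\in\partial B^k_v}|z|,\qquad \log\max_{z\in\partial B^k_v}|z|,
$$
where $|\cdot|$ is the Euclidean norm. Their number does not depend on $k$. So between the logarithmic heights of our two points there is a number whose distance from all of these quantities tends to infinity. After a dilation this number is $0$. Let $\Gamma$ be the unit circle, which is the equator of $\Ch$. Then the following hold.
\begin{enumerate}
\item[(1)] Each face is either \emph{inner}, meaning $|x^k_\sigma|\to0$, or \emph{outer}, meaning $|x^k_\sigma|\to\infty$. Both kinds occur.
\item[(2)] Each circle $\partial B^k_v$ either misses $\Gamma$, or converges to a great circle through $0$ and $\infty$.
\end{enumerate}

The distance from $x^k_\sigma$ to the hyperbolic plane spanned by $\Gamma$ tends to infinity. Hence $(M^k_\sigma)^{-1}(\Gamma)$ shrinks to a point $q_\sigma$. Choose a tripod in $J_\sigma$ that joins the three sides and avoids the discrete set $g_\sigma^{-1}(q_\sigma)$. Adjust its ends slightly so that it joins the three corresponding boundary circles of $\Omega_k$. For large $k$, its image under $f_k$ lies inside $\Gamma$ if $\sigma$ is inner, and outside $\Gamma$ if $\sigma$ is outer. The tripods divide $\overline{\Omega_k}$ into topological disks, one for each edge.

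The edges that separate an inner face from an outer face form a nonempty graph in which all degrees are even. So this graph contains a cycle $\gamma$. Let $e=uv$ be an edge of $\gamma$. By (2), the part of $f_k^{-1}(\Gamma)$ in the piece belonging to $e$ is a compact $1$-manifold with endpoints on $\partial D^k_u\cup\partial D^k_v$. It has an odd number of endpoints on each of the two circles. Hence it contains an arc $\alpha_e$ from $\partial D^k_u$ to $\partial D^k_v$. By (2) again, for every $v\in\gamma$ the disk $B^k_v$ converges to a hemisphere whose boundary is orthogonal to $\Gamma$.

The arcs $\alpha_e$ divide $\overline{\Omega_k}$ into two parts $U^\pm$. The part $U^\pm$ is a disk with one hole for each vertex of $\gamma^\pm$. Give it the pullback of the spherical metric under $f_k$. The boundary terms of the Gauss--Bonnet formula are as follows.
\begin{itemize}
\item The arcs $\alpha_e$ are geodesic.
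\item The arcs on $\partial D_v^k$ with $v\in\gamma$ have bounded length, and their curvature tends to $0$.
\item There are $2|\gamma|$ corners, and their angles tend to $\pi/2$.
\item The hole of $v\in\gamma^\pm$ has total curvature $-2\pi(m_v+1)\cos\rho_v$, where $\rho_v$ is the radius of $B^k_v$. This is at least $-2\pi(m_v+1)$.
\end{itemize}
Let $n^\pm$ be the number of vertices in $\gamma^\pm$. Since the area of $U^\pm$ is nonnegative,
$$
\pi|\gamma|-2\pi\big(m(\gamma^\pm)+n^\pm\big)\leq2\pi(1-n^\pm)+o(1).
$$
Therefore
\begin{equation}\label{sides}
|\gamma|\leq2m(\gamma^+)+2\qquad\text{and}\qquad|\gamma|\leq2m(\gamma^-)+2.
\end{equation}

Next fix $v\in\gamma$, and choose $j=\lfloor(|\gamma|-1)/2\rfloor$ pairwise disjoint edges of $\gamma$ that do not contain $v$. For such an edge $e=uu'$, the path $f_k(\alpha_e)$ leaves $B^k_u$, moves monotonically along $\Gamma$, and enters $B^k_{u'}$. Each of the two disks covers an arc of $\Gamma$ of length $\pi+o(1)$. So a filling maps $D^k_u\cup\alpha_e\cup D^k_{u'}$ onto a set that contains all of $\Gamma$ except for length $o(1)$.

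It follows that some point of $\Gamma\cap\operatorname{int}B^k_v$ has at least $j$ preimages outside $D^k_v$, as well as $m_v+1$ preimages in $D^k_v$. Hence $j\leq d-1-m_v$, and
\begin{equation}\label{through}
|\gamma|\leq2(d-1-m_v)+2\qquad\text{for all }v\in\gamma.
\end{equation}
Inequalities (\ref{sides}) and (\ref{through}) contradict admissibility. This proves the claim.

We return to the original normalization. By the claim we may take every $M^k_\sigma$ to be the identity. Then $f_k\to g_\sigma$ on every $J_\sigma$, and each $B^k_v$ converges to a disk $Q_v\in\cD$.

\subsection{Step 2: The shape of the necks}
Fix an edge $e=uv$, and let $w=t+iy$ be a flat coordinate on the annulus between $D^k_u$ and $D^k_v$. All the other disks lie in a sector of bounded length. So $\overline{\Omega_k}$ contains a rectangle $[-1,L_k+1]\times[0,\pi]$ with $L_k\to\infty$, whose ends converge to cuts in the two interstices at $e$. We call $[0,L_k]\times[0,\pi]$ the \emph{neck}, and we let its lower side lie on $\partial D^k_u$.

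The Schwarzian $q_k$ of $f_k$ in the coordinate $w$ is real on the horizontal sides. So it extends to a $2\pi i$-periodic holomorphic function, which is uniformly bounded for $-\frac12\leq t\leq L_k+\frac12$ by Lemma \ref{schw}. Its Laurent expansion in $e^w$ gives
\begin{equation}\label{laurent}
|q_k(w)-a_k|\leq C\left(e^{-t}+e^{t-L_k}\right)
\end{equation}
on the neck, with bounded real constants $a_k$. Let $a_k\to a$, and consider the real equation $\xi''+\frac12q_k\xi=0$ on the lower side.

If $a>0$, then by Sturm comparison the number of zeros of a solution tends to infinity. This is impossible, since $f_k$ covers $\partial B^k_u$ only $m_u+1$ times.

If $a<0$, then $q_k\leq a/2$ outside two end segments of bounded length. So the transfer matrix of the equation from $t=0$ to $t=L_k$ is unbounded. But this matrix is determined up to sign by the $2$-jets of $f_k$ at the two ends. By Step 1 these converge to $2$-jets of locally injective maps, so the matrix is bounded.

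Therefore $a=0$. By (\ref{laurent}), $\mathcal Sg_\sigma=O(e^{-|t|})$ in the flat coordinate of every cusp of $J_\sigma$. The quadratic differential $\mathcal Sg_\sigma$ is real along the sides, so it extends to the double of $J_\sigma$. The double is a sphere with three punctures, and the extension has at most simple poles there. Hence it vanishes, and $g_\sigma$ is a M\"obius map.

Thus $Q=(Q_v)$ is a packing, with interstices $g_\sigma(\overline{J_\sigma})$. It is normalized, because $g_{\sigma_0}=z+O(1/z)$ is the identity. Moreover, (\ref{laurent}) now shows that $q_k\to0$ uniformly on the neck.

Take any $t_k\in[0,L_k]$. After postcomposition with elements of $G$, the maps $f_k(t_k+w)$ converge to $w$ near the segment $[0,\pi i]$. At the same time, $B^k_u$ and $B^k_v$ converge to the half-planes $\{y\leq0\}$ and $\{y\geq\pi\}$. Since $t_k$ was arbitrary, the following holds for large $k$. The only points of the neck mapped into $B^k_u$ are those of the lower side, and the only points mapped into $B^k_v$ are those of the upper side.

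The image of the lower side runs monotonically along $\partial B^k_u$. It starts on one side of the limiting point of tangency, moves toward that point, and ends on the other side. So it covers all of $\partial B^k_u$ in a fixed neighborhood of the point of tangency. This part of $\partial B^k_u$ therefore misses $B^k_v$, and so $B^k_u$ and $B^k_v$ are disjoint.

Hence $f_k$ maps the neck into the annulus between $B^k_u$ and $B^k_v$. Let $\tilde f_k$ be its lift to a flat coordinate of this annulus. The local convergence above shows that $\tilde f_k'\to1$ uniformly. So $\tilde f_k$ is injective, and it maps the horizontal sides into the two sides of the strip.

Choose a cut near each end of the image of each neck, and divide $\overline{\Omega_k}$ along the preimages of these cuts under $\tilde f_k$. The middle part of a neck is mapped bijectively onto a rectangle in the strip. This rectangle passes through the narrow gap and makes some number $N_e\geq0$ of additional full turns. Each remaining part is close to a truncated interstice of $P$. On it $f_k$ is close to a M\"obius map, and so it is a bijection onto a hexagon.

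This says exactly that $(D^k,f_k)=s_N(B^k)$. Comparing boundary degrees shows that $Q$ has branching $m-\partial N$. In particular $N$ is bounded, and we may take it to be independent of $k$. Proposition \ref{degen} is proved.

\subsection{Step 3: The computation of the degree}
Every nonnegative vector $m'=m-\partial N$ is admissible. Indeed, subtracting $\partial N$ lowers $d$ by $\sum_eN_e\geq(\partial N)_v$, so none of the three terms in Definition \ref{adm} increases.

We first show that $Z(m')$ is compact. Let $Q^k\in Z(m')$, and shrink the disks of $Q^k$ slightly to obtain $B^k$. By Lemma \ref{open}, we can do this so that $\Pi(s_0(B^k))\to P$, while the distance from $B^k$ to $Q^k$ in a complete metric on $\cD^n$ tends to zero. By Proposition \ref{degen}, a subsequence of $B^k$, and hence of $Q^k$, converges to a normalized packing. The branching is locally constant on the set of packings, so the limit lies in $Z(m')$.

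Let $W$ be a small coordinate ball about the identity of $G$. For each of the finitely many $N$ with $m-\partial N\geq0$, choose a small relatively compact neighborhood $O_N$ of $\overline W\cdot Z(m-\partial N)$ in $\cD^n$. We choose it so that all solutions of the equations $I_e=1$ in $\overline{O_N}$ belong to $G\cdot Z(m-\partial N)$. For small $\tau>0$ put
$$
Y_N=\Big\{B\in O_N:\ \varphi(B)\in W,\ \ I_e(B)>1,\ \ \frac\tau2<\frac{\ell_e(B)}{N_e+1}<2\tau\ \text{ for all }e\Big\}.
$$
As $\tau\to0$, the sets $\overline{Y_N}$ accumulate only on $\overline W\cdot Z(m-\partial N)$. So for small $\tau$ they lie in $O_N$, and $s_N$ is defined on them. Define two maps on $\overline{Y_N}$ by
$$
\Phi_0(B)=\Big(\Big(\frac{\ell_e(B)}{N_e+1}\Big)_e,\ \varphi(B)\Big),\qquad
\Phi_1(B)=\big((\ell_e(D))_e,\ \varphi(D)\big),
$$
where $D=\Pi(s_N(B))$. Let $y_\tau=(\tau,\dots,\tau,\mathrm{id})$. Let $D^\tau\in\cC$ be the configuration near $P$ with all $\ell_e=\tau$ and $\varphi=\mathrm{id}$.

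The map $\Phi_0$ is $\Psi$ followed by an orientation preserving change of coordinates. So for small $\tau$,
$$
\deg(\Phi_0,Y_N,y_\tau)=\#(T,m-\partial N).
$$
By Lemma \ref{open} and compactness, the ratios of the edge components of $\Phi_0$ and $\Phi_1$ tend to $1$ as $\tau\to0$, and the difference of their last components tends to $0$, uniformly on $\overline{Y_N}$. Hence the linear homotopy between them avoids $y_\tau$ on $\partial Y_N$. Since $\Psi$ is an orientation preserving chart near $\overline W\cdot P$, we obtain
\begin{equation}\label{local}
\deg\big(\Pi,s_N(Y_N),D^\tau\big)=\#(T,m-\partial N).
\end{equation}

For small $\tau$ the open sets $s_N(Y_N)$ are disjoint, because the ratios in Lemma \ref{open} determine $N$. They contain $\Pi^{-1}(D^\tau)$, by Proposition \ref{degen} and Lemma \ref{open}. So Theorem \ref{koebe} gives
\begin{equation}\label{recursion}
\kappa(m)=\sum_{N\in\mathbb Z_{\geq0}^E}\#(T,m-\partial N),
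\end{equation}
where a term is zero if its vector has a negative entry.

Identity (\ref{recursion}) also holds with $m-\partial S$ in place of $m$, for every $S\subset E$. Multiply these identities by $(-1)^{|S|}$ and add them. On the right, the term $\#(T,m-\partial N)$ receives the coefficient $\sum_{S\subset\operatorname{supp}N}(-1)^{|S|}$, which vanishes unless $N=0$. This proves (\ref{formula}).

If no two branch vertices are adjacent, only $S=\emptyset$ contributes, so $\#(T,m)=\kappa(m)$. This number is positive when (\ref{RH}) holds, and then $Z(m)\neq\emptyset$. Conversely, every packing satisfies (\ref{RH}). \qed

\section{Proof of the Convergence Theorem \ref{conv}}

Part (a) is a special case of Proposition \ref{small}. For part (b) we split the degree of $\Pi$ according to the nearest rational function.

Call a pair $(D,B)$ of families of disks \emph{$\eta$-close} to $R$ if there is $M\in G$ such that $M(B_v)$ lies in the open $\eta$-neighborhood of $R(D_v)$ for every $v$. This is an open condition. We apply it to branched circle maps, and to packings $Q$ through the pair $(P^k,Q)$.

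Let $\delta_k$ be the largest diameter of a disk or an interstice of $P^k$. For each $k$ we use a rotated coordinate in which $\infty$ lies in the interstice of $\sigma_0$. Let $\cC_k$ be the open subset of $\cC$ on which all radii are less than $2\delta_k$ and each center is within $\delta_k$ of the corresponding center of $P^k$.

Let $\eta$ be small, and let $k$ be large in terms of $\eta$. We claim that each packing in $Z(m^k)$, and each element of $\cH(m^k)$ over $\cC_k$, is $\eta$-close to exactly one element of $\cR$. Here we fix a representative of each class. There is at least one such element by Proposition \ref{small}.

Suppose that uniqueness fails for two classes $R,R'$, along a sequence with $\eta\to0$ and $k\to\infty$. Let $M_k,M'_k\in G$ be the corresponding normalizations. The disks $D_v$ become dense in the sphere. Choose three points at which $R$ has distinct values and $R'$ has distinct values. Looking at disks near these points, we see that $M'_kM_k^{-1}$ converges to some $M\in G$. Then $R'=M\circ R$ everywhere, which is a contradiction. The claim follows.

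Fix $R\in\cR$. By the claim, the set $\cH_R$ of branched circle maps over $\cC_k$ that are $\eta$-close to $R$ is open and closed in $\Pi^{-1}(\cC_k)$. Likewise, the set $Z_R$ of packings that are $\eta$-close to $R$ is open and closed in $Z(m^k)$. So $\Pi:\cH_R\to\cC_k$ is proper. Its degree is constant along the path that starts at $D^\tau$ and shrinks all the disks toward their centers.

Near the end of this path, Section \ref{degree} shows that the degree is the sum of the multiplicities of the classes near $R$ whose critical points are the centers of the branched disks. These centers are close to $p_1,\dots,p_s$, so the sum is $\mu(R)$.

At the start of the path we use Step 3. For large $k$ no two branch vertices are adjacent, so only $N=0$ occurs. The proof of (\ref{local}) applies to each open and closed subset of $Z(m^k)$ separately. For small $\tau$, the branched circle maps constructed near $Z_R$ belong to $\cH_R$, because closeness is an open condition. So the degree at $D^\tau$ is the local degree of $\Psi$ at $Z_R$.

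Hence $Z_R$ has local degree $\mu(R)\geq1$, and in particular it is not empty. Finally, let $\eta=\eta_k$ tend to zero slowly, choose $Q^k\in Z_R$, and move $Q^k$ by the element of $G$ in the definition of closeness. By part (a) and the density of the disks, the corresponding discrete rational functions converge uniformly to $R$. \qed

\end{document}
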